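\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathcal N}
\newcommand{\ii}{\mathbf i}
\newcommand{\Ent}{\mathsf H}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}

\title{Almost-Linear Samples Suffice for\\ Deterministic Fourier Interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fourier interpolation is the task of reconstructing, on $[0,T]$, a signal with $k$ arbitrary frequencies in $[-F,F]$ from noisy samples. Song, Sun, Weinstein and Zhang (FOCS 2023) solved it with $\wt O(k^4)$ samples, and Cai, Chen, Shao and Wang (2026) with $\wt O(k)$. Both algorithms sample at random times, and both need the signal and the noise to be fixed beforehand. We remove the randomness. For every constant $\alpha>0$, up to factors $(\log FT)^{O(\log\log FT)}$ and logarithms of the accuracy, we obtain the following.
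\begin{itemize}
\item One explicit set of $k^{1+\alpha}$ sample times gives a constant approximation ratio for all signals and all noise simultaneously, with the noise measured at those times.
\item A deterministic decoder runs in time $k^{3/2+\alpha}$, and in time $k^{1+\alpha}$ at constant accuracy.
\item A randomized decoder for the same samples runs in time $k^{1+\alpha}$ at every accuracy.
\end{itemize}
To our knowledge, robust deterministic sublinear-time algorithms previously needed about $k^2$ samples, even for integer frequencies.

The main tool is a short explicit list of moduli such that every set of integers of a prescribed size is well spread modulo most of them. We build it from Trevisan's extractor and the Chinese remainder code.
\end{abstract}

\section{Introduction}

Sparse Fourier algorithms reconstruct a signal with few tones from far fewer samples than its bandwidth suggests. Most of them pick the sample times at random and succeed with good probability on each fixed input. This is not enough when one sampling pattern is built into a device and then used on many inputs. Nor does it cover noise that depends on the sampling pattern.

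In \emph{Fourier interpolation} the unknown signal is
\[
x^*(t)=\sum_{j=1}^k v_je^{2\pi\ii f_jt},\qquad v_j\in\mathbb C,\quad f_j\in[-F,F],
\]
with no separation between the frequencies. We observe $x=x^*+g$ at times of our choice in $[0,T]$. The aim is to approximate $x^*$ in the norm $\|z\|_T^2=\frac1T\int_0^T|z(t)|^2dt$, up to a constant multiple of the noise level plus $\delta\|x^*\|_T$.

Chen, Kane, Price and Song \cite{ckps} gave the first polynomial-time algorithm. Song, Sun, Weinstein and Zhang \cite{sswz} reduced the cost to $\wt O(k^4)$ samples and $\wt O(k^{4\omega})$ time, where $\omega$ is the matrix multiplication exponent. The results of \cite{ccswa,zhang} lowered the $4$ to $3$. Cai, Chen, Shao and Wang \cite{ccswb} then reached $\wt O(k)$ samples and time. All these algorithms sample at random. We show that almost linearly many \emph{fixed} samples are enough.

\begin{table}[ht]
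\centering\small
\begin{tabular}{|l|c|c|c|c|}\hline
Reference & Sample times & Samples & Time & Output size\\\hline
\cite{ckps} & random & $k^{51}$ & $k^{10\omega+40}$ & $k^{10}$\\
\cite{sswz} & random & $k^4$ & $k^{4\omega}$ & $k^4$\\
\cite{ccswa,zhang}, constant $\delta$ & random & $k^3$ & $k^{3\omega}$ & $k^3$\\
\cite{ccswb}, constant $\delta$ & random & $k$ & $k$ & $k^\dagger$\\\hline
Deterministic decoder, constant $\delta$ & fixed & $k^{1+\alpha}$ & $k^{1+\alpha}$ & $k^\dagger$\\
Deterministic decoder & fixed & $k^{1+\alpha}$ & $k^{3/2+\alpha}$ & $k^\dagger$\\
Randomized decoder & fixed & $k^{1+\alpha}$ & $k^{1+\alpha}$ & $k^\dagger$\\
Deterministic, Fourier-sparse output & fixed & $k^{1+\alpha}$ & $k^{2\omega}$ & $k^2$\\\hline
\end{tabular}
\caption{Dependence on $k$, ignoring logarithms. The last four rows are Theorem~\ref{thm:main}. A dagger marks an output made of Haar--Fourier functions (in \cite{ccswb}) or of tones restricted to intervals (here).}
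\end{table}

With fixed sample times the noise cannot be measured by $\|g\|_T$, which ignores the values of $g$ on any finite set. For a finite set $S$ with nonnegative weights $w_t$ summing to one, we use
\[
\|g\|_{S,w}^2:=\sum_{t\in S}w_t|g(t)|^2\le\sup_t|g(t)|^2 .
\]
A signal is \emph{piecewise $s$-sparse} if it is a sum of $s$ terms $v\,\mathbf 1_I(t)e^{2\pi\ii ft}$, where each $I$ is an interval.

\begin{theorem}[Main Theorem]\label{thm:main}
Fix $\alpha\in(0,1)$. Let $k\ge2$, $FT\ge4$ and $\delta,\rho\in(0,1/2)$. For some
\[
m=k^{1+\alpha}\cdot(\log FT)^{O(\log\log FT)}\cdot\poly\log(1/\delta),
\]
a set $S\subset[0,T]$ of at most $m$ times and weights $w$ can be computed deterministically from $(k,F,T,\delta)$ in $O(m)$ time, with the following property. For \emph{every} $k$-Fourier-sparse $x^*$ with frequencies in $[-F,F]$ and \emph{every} $g$, a deterministic decoder reads $x^*+g$ on $S$ and outputs a piecewise $O(k\log^4(k/\delta))$-sparse signal $y$ with
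\begin{equation}\label{eq:main}
\|y-x^*\|_T\lesssim\|g\|_{S,w}+\delta\|x^*\|_T .
\end{equation}
Moreover:
\begin{enumerate}
\item The decoder takes $O(m\sqrt k)$ time, and $O(m)$ time if $\delta\ge k^{-\alpha/11}$.
\item A randomized decoder for the same $S$ takes $O(m\log(1/\rho))$ time for all $\delta$. On every input it achieves \eqref{eq:main} with probability at least $1-\rho$.
\item In $k^{2\omega}\poly\log(k/\delta)$ further deterministic time, $y$ can be converted to a $k^2\poly\log(k/\delta)$-Fourier-sparse signal with frequencies in $[-F,F]$ that satisfies \eqref{eq:main}.
\end{enumerate}
All implied constants depend only on $\alpha$.
\end{theorem}

A random shift of the design recovers the usual guarantee in terms of $\|g\|_T$ (Corollary~\ref{cor:oblivious}). The exponent of $k$ in the sample bound cannot be below $1$, since some nonzero $k$-sparse signal vanishes at any $k-1$ given times.

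The ideal statement would be a deterministic algorithm with $k\cdot\poly\log(kFT/\delta)$ samples and time, and we do not reach it. The overhead $k^\alpha$ remains, and our approximation ratio grows as $\alpha\to0$. The dependence on $FT$ is worse than in the randomized algorithms, although it is only $k^{o(1)}$ when $FT\le\exp(\poly\log k)$. For small $\delta$, our almost-linear-time decoder still uses private randomness.

\subsection{Related works}

\paragraph{Sparse Fourier transform in the discrete setting.}
Randomized algorithms with nearly linear dependence on $k$ are well established \cite{gms,hikp}. The deterministic algorithms of Iwen \cite{iwen} and of Li and Nakos \cite{ln} are quadratic in $k$. Cheraghchi and Indyk \cite{ci} obtained deterministic time $k^{1+\alpha}\poly\log N$ for the Walsh--Hadamard transform, with an $\ell_1/\ell_1$ guarantee. They use $\mathbb F_2$-linear condensers, which do not apply to integer frequencies. Theorem~\ref{thm:periodic} below gives $k^{1+\alpha}$ samples for integer frequencies, with the type of $\ell_2/\ell_1$ guarantee found in \cite{iwen}.

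\paragraph{Sparse Fourier transform in the continuous setting.}
Under a frequency gap, Price and Song \cite{ps} gave a randomized algorithm, and Li, Song and Xie \cite{lsx} gave a deterministic one that is quadratic in $k$. Without a gap, \cite{ccswb} shows that $\wt O(k)$ random times preserve the norms of all $k$-sparse signals at once. That set is not explicit, and the accompanying decoder takes exponential time. Their fast algorithm uses the approximate sparsity of every $k$-sparse signal in one fixed basis. Our reduction to integer frequencies follows the same plan, with smooth time filters in place of their Haar--Fourier basis.

\section{Technical Overview}

\subsection{High-level approach}
We cut $[0,T]$ into logarithmically many overlapping intervals that shrink towards the endpoints, and we place a smooth filter on each. Every filtered piece of $x^*$ is uniformly close to a trigonometric polynomial with $K=\wt O(k)$ terms. Uniform closeness matters, because the samples are fixed. It then remains to recover a $K$-sparse vector of Fourier coefficients, indexed by integers in $[-N,N]$.

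\subsection{Our techniques for frequency estimation}
Sampling at $W$ equally spaced points hashes each frequency $f$ to $f\bmod W$. Two frequencies agree modulo at most $\log(2N)$ primes, so about $K$ primes of size about $K$ isolate everything. This is the argument of \cite{iwen}, and it costs $K^2$ samples.

\paragraph{Spreading with few moduli.}
We first hash modulo products of small primes, selected by a Nisan--Wigderson design \cite{nw,rrv}. Trevisan's analysis \cite{trevisan} shows that any $B$ frequencies are spread over roughly $B$ bins by most of these products. The number of products does not grow with $B$. The analysis uses only the distance of the Chinese remainder code, so no finite-field linearity is needed.

\paragraph{Several levels.}
Spreading allows some exceptional frequencies, and these might carry most of the energy. We therefore use constantly many scales $B$. Scale $B$ follows the spreading step with about $\sqrt{K/B}$ primes of size about $\sqrt{K/B}$, so it costs about $K$ samples. Coarse scales have few exceptions but are accurate only on small sets. Fine scales are accurate on large sets but have more exceptions. We let each scale reject the largest corrections proposed by the next one.

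Hashing at several scales followed by noise reduction comes from the HHS algorithm \cite{gstv}. Extractors were combined with incoherent blocks by Indyk \cite{indyk}. Those works allow general linear measurements, whereas ours must be point samples.

\subsection{Our techniques for Fourier interpolation}
The Fourier coefficients of $x^*$ on $[0,T]$ are values of a rational function of degree at most $k$. Away from its zeros and poles this function is nearly a polynomial, and our filters annihilate polynomials. This gives the sparsity of the filtered pieces, with polylogarithmic dependence on $1/\delta$. To produce one global Fourier-sparse signal, we use Zhang's growth bound \cite{zhang} to show that the frequencies found in the interior also describe $x^*$ near the endpoints.

\section{Organization}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:energy} collects bounds on sparse signals. Section~\ref{sec:filter} constructs the time filters and proves that the filtered signals are sparse. Section~\ref{sec:hash} constructs the moduli. Section~\ref{sec:freq} solves the problem for integer frequencies, and Section~\ref{sec:recon} proves Theorem~\ref{thm:main}. Section~\ref{sec:structure} summarizes the algorithm.

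\appendix

\section{Preliminaries}\label{sec:prelim}
We rescale time so that $T=1$. Write $e(u)=e^{2\pi\ii u}$, and write $\|z\|$ for the norm of $L^2[0,1]$. The Fourier transform of an integrable function is $\wh z(\xi)=\int_\R z(t)e(-\xi t)\,dt$. For a vector $v$, let $v_U$ be its restriction to $U$, and put
\[
\|v\|_{(s)}:=\max_{|U|\le s}\|v_U\|_2 .
\]
Logarithms are binary, and $\Ent$ is Shannon entropy. The letters $C$ and $c$ denote positive constants that may change between occurrences. Lists may contain repetitions. As in \cite{ckps,sswz}, time counts exact arithmetic operations and evaluations of elementary functions.

\section{Energy Bounds of Fourier Sparse Signals}\label{sec:energy}
We use two known inequalities. In both, $z$ has at most $k$ real frequencies.

\begin{theorem}[\cite{kos}; {\cite[Theorem 2.3]{erdelyi}}]\label{thm:sup}
For $t\in[0,1]$ we have $|z(t)|\lesssim k\|z\|$.
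\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{zhang}}]\label{thm:growth}
For $t\in\R$ we have $|z(t)|\lesssim k\exp\big(8k\sqrt{\dist(t,[0,1])}\big)\|z\|$.
\end{theorem}
This is Zhang's bound rescaled to $[0,1]$, using $\operatorname{arcosh}(1+2s)\le2\sqrt s$. We need it only for part 3 of Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:diff}
Let $\Lambda\subset\R$ have at most $k$ elements. Let $\mathcal D=\frac1{2\pi\ii}\frac d{dt}$ act on the span of $\{e(ft):f\in\Lambda\}$ in $L^2[0,1]$. There is a constant $C_0$ such that, for every real $\xi$,
\[
\|\mathcal D-\xi\|\le\max_{f\in\Lambda}|f-\xi|+C_0k^2 .
\]
If $\dist(\xi,\Lambda)\ge2C_0k^2$, then also $\|(\mathcal D-\xi)^{-1}\|\le2/\dist(\xi,\Lambda)$.
\end{lemma}
\begin{proof}
Integration by parts gives
\[
\langle\mathcal Du,v\rangle-\langle u,\mathcal Dv\rangle=\frac{u(1)\overline{v(1)}-u(0)\overline{v(0)}}{2\pi\ii}.
\]
By Theorem~\ref{thm:sup}, $\mathcal D-\mathcal D^*$ is a sum of two rank-one operators of norm $O(k^2)$. Choose an orthonormal basis in which $\mathcal D$ is upper triangular. Its diagonal lists $\Lambda$. Its strictly upper part equals that of $\mathcal D-\mathcal D^*$, and so has Frobenius norm $O(k^2)$. Both claims follow.
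\end{proof}

\section{Filter in Time Domain}\label{sec:filter}

\subsection{Time domain filter construction}
Let $\beta(u)=e^{-1/u}$ for $u>0$, and $\beta(u)=0$ otherwise. Put
\[
\chi(u)=\frac{\beta(u-1)}{\beta(u-1)+\beta(2-u)},\qquad G_i(t)=\chi(2^it)+\chi(2^i(1-t))-1\quad(i\ge2).
\]
The step $\chi$ increases from $0$ to $1$ on $[1,2]$ and satisfies the standard Gevrey bounds $|\chi^{(l)}|\le C^{l+1}(l!)^2$. The function $G_i$ equals $1$ on $[2^{1-i},1-2^{1-i}]$ and vanishes outside $[2^{-i},1-2^{-i}]$.

\begin{definition}[Filters]
Each filter $H$ comes with a wider filter $\bar H$ and an interval $I\subset[0,1]$. The filter of index $2$ has $H=G_2$, $\bar H=G_3$ and $I=[1/8,7/8]$. For $i\ge3$ there are two filters of index $i$. One is given by
\[
H(t)=\chi(2^it)-\chi(2^{i-1}t),\qquad\bar H(t)=\chi(2^{i+1}t)-\chi(2^{i-2}t),\qquad I=[2^{-i-1},2^{3-i}].
\]
The other is its reflection under $t\mapsto1-t$.
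\end{definition}

The filters of index at most $i$ sum to $G_i$. Both $H$ and $\bar H$ take values in $[0,1]$ and are supported in $I$, and $\bar HH=H$. Every point lies in $O(1)$ of the intervals. With $\ell=|I|$, both $H$ and $\bar H$ satisfy
\begin{equation}\label{eq:gevrey}
|H^{(l)}(t)|\lesssim(Cl^2/\ell)^l,\qquad|\wh H(\xi)|\lesssim\ell\exp\big(-c\sqrt{\ell|\xi|}\big).
\end{equation}
The second bound follows from the first by integrating by parts about $c\sqrt{\ell|\xi|}$ times.

\subsection{Sparsity of the filtered signal}

\begin{lemma}\label{lem:sparse}
Let $z$ have a set $\Lambda$ of at most $k$ real frequencies. Let $H$ be a filter whose interval $I$ has length $\ell$, and let $L\ge2$ be an integer. There is a signal $p$ with $O(kL^2\log(kL))$ frequencies such that
\[
\sup_{t\in I}|z(t)H(t)-p(t)|\le\poly(k,L,1/\ell)\,2^{-L}\|z\| .
\]
These frequencies lie in $\Z/\ell$, within distance $R=C(k^2+L^2/\ell)$ of $\Lambda$.
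\end{lemma}
\begin{proof}
Assume $\|z\|=1$. On $I$ we have $zH=\ell^{-1}\sum_{\xi\in\Z/\ell}\wh{zH}(\xi)e(\xi t)$. We bound the sum of the absolute values of all but a few coefficients.

\emph{Distant frequencies.} Suppose $\dist(\xi,\Lambda)>R$, and put $u=(\mathcal D-\xi)^{-L}z$. Integrating by parts $L$ times, and using Lemma~\ref{lem:diff} and \eqref{eq:gevrey}, gives
\[
|\wh{zH}(\xi)|=(2\pi)^{-L}\Big|\int u(t)H^{(L)}(t)e(-\xi t)\,dt\Big|\lesssim\Big(\frac R{2\dist(\xi,\Lambda)}\Big)^L .
\]
These terms sum to $O(kR\ell2^{-L})$. Only $O(kR\ell)$ other points of $\Z/\ell$ remain. It therefore suffices to show that $|\wh{zH}(\xi)|\lesssim2^{-L}$ for all but $O(kL^2\log(kL))$ points of $\Z/\ell$.

\emph{A rational function.} Choose $\theta$ so that $\Z+\theta$ avoids $\Lambda$, and write $z=\sum_fv_fe(ft)$. The coefficient of $z$ at $s$, in the orthonormal basis $\{e(st)\}_{s\in\Z+\theta}$, is
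\[
r(s)=\sum_{f\in\Lambda}v_f\frac{e(f-\theta)-1}{2\pi\ii(f-s)} .
\]
The rational function $r$ has at most $2k$ zeros and poles, counted with multiplicity. Also $|r|\le1$ on $\Z+\theta$. Since $H$ vanishes near the integers, Poisson summation gives $\sum_sq(s)\wh H(\xi-s)=0$ for every polynomial $q$. Hence
\begin{equation}\label{eq:annihilate}
\wh{zH}(\xi)=\sum_{s\in\Z+\theta}\big(r(s)-q(s)\big)\wh H(\xi-s).
\end{equation}

\emph{Regular frequencies.} Put $A=C_1L^2/\ell$, with $C_1$ large. Call $\xi$ regular if $\sum_\zeta1/|\xi-\zeta|\le1/(8A)$, where $\zeta$ runs over the zeros and poles of $r$. For regular $\xi$, factoring $r$ shows that $|r(s)/r(\xi)|\in[3/4,4/3]$ on the complex disc $|s-\xi|\le2A$. This disc meets $\Z+\theta$, so $|r|\le2$ on it.

Let $q$ be the Taylor polynomial of $r$ at $\xi$ of degree $L-1$. By Cauchy's estimates, $|r(s)-q(s)|\le4\cdot2^{-L}$ when $|s-\xi|\le A$. Since $\sum_s|\wh H(\xi-s)|=O(1)$, these terms contribute $O(2^{-L})$ to \eqref{eq:annihilate}. If $s\in\Z+\theta$ and $|s-\xi|=aA$ with $a>1$, then
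\[
|r(s)-q(s)|\le5a^L,\qquad|\wh H(\xi-s)|\lesssim\ell e^{-8L\sqrt a}.
\]
These terms also contribute $O(2^{-L})$.

\emph{Counting irregular frequencies.} Set aside the $O(k)$ points of $\Z/\ell$ within $1/\ell$ of some $\operatorname{Re}\zeta$. For any $\xi$, the terms $1/|\xi-\zeta|$ with $|\xi-\operatorname{Re}\zeta|>32kA$ total at most $1/(16A)$. The other terms, summed over all remaining $\xi\in\Z/\ell$, total $O(k\ell\log(kA\ell))$. They must contribute at least $1/(16A)$ at each irregular point. So there are $O(kA\ell\log(kA\ell))=O(kL^2\log(kL))$ irregular points.
\end{proof}

\section{Hashing the Frequencies}\label{sec:hash}
In this section and the next, frequencies are integers in $[-N,N]$, where $N\ge16$. Put $n=\lceil\log(2N+1)\rceil$. Two distinct frequencies are congruent modulo fewer than $n$ primes.

\subsection{Spreading moduli}
The next lemma is Trevisan's construction \cite{trevisan}, with the weak designs of Raz, Reingold and Vadhan \cite{rrv}, applied to residues modulo primes. We give a direct entropy proof of the version we need.

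\begin{lemma}\label{lem:spread}
Fix $\gamma\in(0,1/2)$. For each integer $1\le B\le N$ one can compute, in time $n^{O(\log n)}$, a list $\mathcal P$ of $n^{O(\log n)}$ positive integers, each at most $B$, with the following property. If $X$ is uniform on any set of $B$ frequencies, then
\[
\E_{P\in\mathcal P}\Ent(X\mid X\bmod P)\le\gamma\log B+O(\log n).
\]
The implied constants depend on $\gamma$.
\end{lemma}
\begin{proof}
Put $\varepsilon=\gamma/2$, $a=\lceil C_\gamma\log n\rceil$ and $M=2^a$. Label the first $M$ primes $q_u$ by $u\in\{0,1\}^a$. They are at most $\bar q=2aM$. Choose $C_\gamma$ large enough that
\begin{equation}\label{eq:rate}
(1-1/M)\big(a-\log(n+1)\big)\ge(1-\varepsilon)\log\bar q .
\end{equation}

\emph{One prime.} Let $Y$ be uniform on at least $M$ frequencies. The collision probability of $Y\bmod q_u$, averaged over $u$, is at most $(n+1)/M$. Entropy is at least the negative logarithm of the collision probability. Jensen's inequality therefore gives
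\begin{equation}\label{eq:oneprime}
\E_u\Ent(Y\bmod q_u)\ge a-\log(n+1).
\end{equation}

\emph{The design.} Put $s=\lfloor e^{-\varepsilon}(\log B-2a)/\log\bar q\rfloor$. If $s\le0$, then $\log B=O(\log n)$ and $\mathcal P=\{1\}$ works. Otherwise take $a$ disjoint groups of $b=\lceil a/\varepsilon\rceil$ indices. We choose sets $A_1,\dots,A_s$, each containing one index from every group, such that
\begin{equation}\label{eq:design}
\sum_{j<i}2^{|A_i\cap A_j|}\le e^\varepsilon s\qquad\text{for all }i.
\end{equation}
For a uniformly random $A_i$, each summand has expectation $(1+1/b)^a\le e^\varepsilon$. So a valid $A_i$ exists, and we find one by trying all $b^a$ choices. The list $\mathcal P$ consists of the numbers
\[
P_\sigma=\prod_{i=1}^sq_{\sigma|A_i}\le\bar q^{\,s}\le B,\qquad\sigma\in\{0,1\}^{ab}.
\]
Its length and its construction time are $2^{O(a^2)}=n^{O(\log n)}$.

\emph{The entropy bound.} Write $X_i=X\bmod q_{\sigma|A_i}$. Fix $i$ and the bits of $\sigma$ outside $A_i$. As the remaining bits vary, at most $e^\varepsilon s$ primes occur as $q_{\sigma|A_j}$ with $j<i$, by \eqref{eq:design}. Let $Z$ list the residues of $X$ modulo all these primes. Then $Z$ does not depend on $\sigma|A_i$, and it determines $X_1,\dots,X_{i-1}$ for every value of $\sigma|A_i$.

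The variable $Z$ takes at most $\bar q^{\,e^\varepsilon s}\le B/M^2$ values. So, with probability at least $1-1/M$, the point $X$ lies in a fibre of $Z$ with at least $M$ elements. Applying \eqref{eq:oneprime} in these fibres, and then \eqref{eq:rate}, gives
\[
\E_{\sigma|A_i}\Ent(X_i\mid X_1,\dots,X_{i-1})\ge\E_{\sigma|A_i}\Ent(X_i\mid Z)\ge(1-\varepsilon)\log\bar q .
\]
Since $X\bmod P_\sigma$ determines all the $X_i$, the chain rule yields
\[
\E_\sigma\Ent(X\bmod P_\sigma)\ge(1-\varepsilon)s\log\bar q\ge(1-2\varepsilon)\log B-O(a).
\]
Subtract this from $\Ent(X)=\log B$.
\end{proof}

\subsection{Frequency isolation}
Fix a positive integer $J$, on which constants may now depend. Let $K=\Delta^J\le N$ for an integer $\Delta\ge2$. For a vector $v$ and a modulus $W$, define the \emph{interference} at $f$ by
\[
\mathcal I_W(v,f)=\sum_{f'\ne f,\ f'\equiv f\ (\mathrm{mod}\ W)}|v_{f'}| .
\]

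\begin{lemma}\label{lem:isolate}
Let $1\le B\le K$ be an integer and let $\lambda>0$. Take $\mathcal P$ from Lemma~\ref{lem:spread} with $\gamma=1/(34J)$. Put $\Gamma=\Delta n^C$, with $C$ large, and $Q=\lceil20\Gamma n/(B\lambda)\rceil$. Let $\mathcal W$ list the products $Pp$, where $P\in\mathcal P$ and $p$ is one of the first $Q$ primes. Then, for every vector $v$, all but at most $B-1$ frequencies $f$ satisfy
\[
\Pr_{W\in\mathcal W}\big[\mathcal I_W(v,f)>\lambda\|v\|_1\big]\le0.1 .
\]
\end{lemma}
\begin{proof}
Suppose that $B$ frequencies violate the bound. Let $U$ be their set, and let $X$ be uniform on $U$. The entropy $\Ent(X\mid X\bmod P)$ is the expected logarithm of the number of elements of $U$ congruent to $X$ modulo $P$. Let $\mathcal E$ be the event that this number is at most $\Gamma$. Lemma~\ref{lem:spread} and Markov's inequality give $\Pr_{X,P}[\mathcal E]\ge1-1/34$.

Fix $P$. A residue class with at most $\Gamma$ elements of $U$ contains $X$ with probability at most $\Gamma/B$. Thus
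\[
\E_X\big[\mathbf 1_{\mathcal E}\,\mathcal I_P(v,X)\big]\le\Gamma\|v\|_1/B .
\]
Each $f'\ne X$ is congruent to $X$ modulo $p$ with probability at most $n/Q$. Hence
\[
\E_{X,P,p}\big[\mathbf 1_{\mathcal E}\,\mathcal I_{Pp}(v,X)\big]\le\lambda\|v\|_1/20 .
\]
It follows that $\Pr_{X,W}[\mathcal I_W(v,X)>\lambda\|v\|_1]\le1/34+1/20<0.1$. This contradicts the choice of $U$.
\end{proof}

\section{Frequency Estimation}\label{sec:freq}

\subsection{Frequency estimation for a single bin}
Let $\mathcal Q$ consist of the $(n+1)$-st through the $3n$-th primes. Its largest member is at most the square of its smallest. Define a distribution of \emph{offsets} $\tau=l/q$ by choosing $q\in\mathcal Q$ and then $l\in\{0,\dots,q-1\}$ uniformly. There are $\poly(n)$ offsets. The following lemma uses Chinese remaindering with errors \cite{grs}.

\begin{lemma}\label{lem:locate}
A deterministic $\poly(n)$-time procedure \textsc{Locate} takes the values $Y(\tau)$ at all offsets and returns a frequency. If $\E_\tau|Y(\tau)-ve(f\tau)|^2<|v|^2/100$ for some $v$ and some frequency $f$, it returns $f$.
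\end{lemma}
\begin{proof}
For each $q$, record the position of a largest entry of the normalized discrete Fourier transform of $l\mapsto Y(l/q)$. This position is $f\bmod q$ whenever the mean squared error for $q$ is below $|v|^2/4$. So at most $4\%$ of the recorded residues are wrong.

Let $\Pi$ be the product of all the primes, and let $E$ be the product of the wrong ones. Then $2NE^2<\Pi$. Let $r\in[0,\Pi)$ have the recorded residues. We have $r=f+b\Pi/E$ for an integer $b$, so
\[
|r/\Pi-b/E|\le N/\Pi<1/(2E^2).
\]
By Legendre's theorem, $b/E$ is a continued-fraction convergent of $r/\Pi$. For every convergent $\kappa$, test whether $r-\kappa\Pi$ is an integer in $[-N,N]$ that agrees with $96\%$ of the residues. The frequency $f$ passes. No other frequency passes, because it shares fewer than half of its residues with $f$. If no candidate passes, return $0$.
\end{proof}

\subsection{\textsc{HashToBins} procedure}
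Consider a function $\varphi(u)=\sum_{|f|\le N}d_fe(fu)+g(u)$ on $\R/\Z$, with $d$ and $g$ arbitrary. For a modulus $W$, one FFT per offset computes
\[
Y_b(\tau)=\frac1W\sum_{l=0}^{W-1}\varphi(l/W+\tau)e(-bl/W)=\sum_{f\equiv b\ (\mathrm{mod}\ W)}d_fe(f\tau)+g_b(\tau)
\]
for all residues $b$. Here $g_b$ is the contribution of $g$. Put $\nu_{W,b}^2=\E_\tau|g_b(\tau)|^2$. Parseval's identity gives
\begin{equation}\label{eq:parseval}
\sum_b\nu_{W,b}^2=\E_{l,\tau}|g(l/W+\tau)|^2=:\nu_W^2 .
\end{equation}
The procedure \textsc{HashToBins} runs \textsc{Locate} on every $Y_b$. If the answer $f$ is congruent to $b$, it sets $z^W_f=\E_\tau[Y_b(\tau)e(-f\tau)]$. All other entries of $z^W$ are zero.

\begin{lemma}\label{lem:bin}
Every frequency $f$ satisfies $|z^W_f-d_f|\le10\big(\mathcal I_W(d,f)+\nu_{W,f\bmod W}\big)$.
\end{lemma}
\begin{proof}
Let $\epsilon$ be the sum in parentheses. In the bin of $f$, the root mean square of $Y_b(\tau)-d_fe(f\tau)$ is at most $\epsilon$. If \textsc{Locate} returns $f$ there, the estimation error is at most $\epsilon$. Otherwise $z^W_f=0$, and $|d_f|\le10\epsilon$ by Lemma~\ref{lem:locate}.
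\end{proof}

\subsection{Estimation at one level}
Put $\eta=c_J/\Delta<1/4$, for a small constant $c_J$. For $0\le j\le J$ put $B_j=\Delta^j$. For $0\le j<J$, let $\mathcal W_j$ be the list of Lemma~\ref{lem:isolate} with parameters
\[
B=B_j,\qquad\lambda=\lambda_j:=\eta/\sqrt{KB_{j+1}} .
\]
Define a probability measure $\mu$ on $\R/\Z$ as follows. Choose a level $j$, then $W\in\mathcal W_j$, then $l\in\{0,\dots,W-1\}$, each uniformly. Choose an offset $\tau$, and take the point $l/W+\tau$. Our sample set is the whole support of $\mu$. With $\nu^2=\E_\mu|g|^2$, we have $\E_{W\in\mathcal W_j}\nu_W^2\le J\nu^2$ for every $j$.

Call a real number \emph{central} for a list if at least $40\%$ of the entries are at least it and at least $40\%$ are at most it. Let $z^{(j)}$ be any vector whose real and imaginary parts are, coordinate by coordinate, central for $(z^W)_{W\in\mathcal W_j}$. The coordinatewise median is one such vector.

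\begin{lemma}\label{lem:level}
For every set $U$ of at most $4B_{j+1}$ frequencies there is a set $E\subset U$, with $|E|\le2(B_j-1)$, such that
\[
\|(z^{(j)}-d)_{U\setminus E}\|_2\le\Theta:=C\Big(\frac{\eta\|d\|_1}{\sqrt K}+\sqrt J\,\nu\Big).
\]
Here $C$ is an absolute constant.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:isolate} to $d$ and to the indicator vector of $U$. Let $E$ contain the elements of $U$ that are exceptional in either application. For $f\in U\setminus E$ we have three facts.
\begin{itemize}
\item For at least $90\%$ of the moduli, $\mathcal I_W(d,f)\le\lambda_j\|d\|_1$.
\item For at least $90\%$ of the moduli, $f$ is the only element of $U$ in its bin. Indeed, the number of other elements is at most $\lambda_j|U|\le4\eta<1$.
\item For at least $40\%$ of the moduli, $|z^{(j)}_f-d_f|\le\sqrt2\,|z^W_f-d_f|$. To see this, apply centrality to the real or imaginary part, whichever has the larger error.
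\end{itemize}
All three hold for at least $20\%$ of the moduli. Lemma~\ref{lem:bin} then gives
\[
|z^{(j)}_f-d_f|^2\lesssim\lambda_j^2\|d\|_1^2+\E_W\big[\mathbf 1\{f\text{ is the only element of $U$ in its bin}\}\,\nu^2_{W,f\bmod W}\big].
\]
Sum over $f\in U\setminus E$. For each $W$, every bin is counted at most once, so \eqref{eq:parseval} bounds the sum of the expectations by $J\nu^2$. Finally, $|U|\lambda_j^2\le4\eta^2/K$.
\end{proof}

\subsection{Merging the levels}
Set $y^{(0)}=z^{(0)}$. For $1\le j<J$, let $D_j$ index the $2B_j$ largest entries of $|z^{(j)}-y^{(j-1)}|$, with ties broken arbitrarily. Define
\begin{equation}\label{eq:merge}
y^{(j)}_f=\begin{cases}y^{(j-1)}_f,&f\in D_j,\\ z^{(j)}_f,&f\notin D_j.\end{cases}
\end{equation}

\begin{lemma}\label{lem:merge}
We have $\|y^{(J-1)}-d\|_{(2K)}\le3^J\Theta$.
\end{lemma}
\begin{proof}
Put $\epsilon_j=\|y^{(j)}-d\|_{(2B_{j+1})}$. Level $0$ has no exceptions, so $\epsilon_0\le\Theta$. Let $j\ge1$ and $|U|\le2B_{j+1}$. Apply Lemma~\ref{lem:level} to $U\cup D_j$ to obtain $E$.

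The error of $y^{(j)}$ on $U\cap D_j$ is at most $\epsilon_{j-1}$. Its error on $U\setminus(D_j\cup E)$ is at most $\Theta$. It remains to treat $E\setminus D_j$. We have $|E\setminus D_j|\le|D_j\setminus E|$, and $D_j$ holds the largest differences. Therefore
\[
\|(z^{(j)}-y^{(j-1)})_{E\setminus D_j}\|_2\le\|(z^{(j)}-y^{(j-1)})_{D_j\setminus E}\|_2\le\Theta+\epsilon_{j-1}.
\]
So the error on $E\setminus D_j$ is at most $\Theta+2\epsilon_{j-1}$. Altogether $\epsilon_j\le3\epsilon_{j-1}+2\Theta$, which proves the lemma.
\end{proof}

\subsection{Recovery of integer frequencies}

\begin{theorem}\label{thm:periodic}
Fix $J\ge1$. Let $2\le K\le N$ and $N\ge16$. For some $m_0=K^{1+5/J}(\log N)^{O(\log\log N)}$, a probability measure $\mu$ on at most $m_0$ points of $\R/\Z$ can be computed in $O(m_0)$ time, with the following property. Suppose
\[
\varphi(u)=\sum_{|f|\le N}(a^*_f+b_f)e(fu)+g(u),
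\]
where $a^*$ is $K$-sparse and $b,g$ are arbitrary. For each integer $s\ge1$, a deterministic algorithm reads $\varphi$ on the support of $\mu$ and returns a $K$-sparse vector $a$ with
\[
\|a-a^*\|_2\lesssim K^{-s/J}\|a^*\|_2+\big(\textstyle\E_\mu|g|^2\big)^{1/2}+\|b\|_2+\|b\|_1/\sqrt K .
\]
It takes $O(m_0)$ time if $s=1$, and $O(sm_0\sqrt K)$ time in general. A randomized version takes $O(sm_0\log(2s/\rho))$ time and fails with probability at most $\rho$.
\end{theorem}
\begin{proof}
Increasing $K$ and $N$ by constant factors, we may assume $K=\Delta^J\le N$. Start from $a=0$ and perform $s$ rounds. In each round, subtract the signal with coefficients $a$, so that $d=a^*-a+b$. Compute $y=y^{(J-1)}$. The new vector $a'$ consists of the $K$ largest entries of $a+y$, as in iterative hard thresholding.

\paragraph{Correctness.}
Let $U$ be the union of the supports of $a'$ and $a^*$. The vector $a'$ is a best $K$-sparse approximation to $(a+y)_U$. Hence
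\[
\|a'-a^*\|_2\le2\|(a+y-a^*)_U\|_2\le2\|y-d\|_{(2K)}+2\|b\|_2 .
\]
Also $\|d\|_1\le\sqrt{2K}\|a-a^*\|_2+\|b\|_1$. For $c_J$ small enough, Lemma~\ref{lem:merge} gives
\[
\|a'-a^*\|_2\le\Delta^{-1}\|a-a^*\|_2+O\big(\nu+\|b\|_2+\|b\|_1/\sqrt K\big).
\]
Iterating proves the error bound.

\paragraph{Sample complexity.}
At level $j$, the number of primes in Lemma~\ref{lem:isolate} is
\[
Q_j\le\Delta^{5/2}n^{O(1)}\sqrt{K/B_j}.
\]
There are $n^{O(\log n)}Q_j$ moduli, each of size $O(B_jQ_j\log Q_j)$. Their sum is at most $K\Delta^5n^{O(\log n)}$. The offsets add a factor $\poly(n)$.

\paragraph{Time complexity.}
\textsc{HashToBins} takes $W\poly(n)$ time for the modulus $W$. Medians, merging and thresholding only require sorting the nonzero entries. So the first round takes $O(m_0)$ time. In later rounds we also subtract $a_fe(f\tau)$ from the bin $f\bmod W$, for every $f$ in the support of $a$. This costs $K\poly(n)$ per modulus, and $O(m_0\sqrt K)$ per round.

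\paragraph{The randomized version.}
In each round and at each level, process only $O(\log(NJs/\rho))$ independent uniformly random moduli, and take their median. By Hoeffding's inequality and a union bound over all frequencies, levels and rounds, these medians are all central with probability at least $1-\rho$. The analysis used nothing else about them. Each modulus costs $(W+K)\poly(n)=O(m_0)$ time.
\end{proof}

For extremely large $N$ one can instead use a single level, with $J=1$, $\mathcal P=\{1\}$, $\Gamma=1$ and constant $\eta$. Each round then halves the error, and the cost is the familiar $K^2\poly\log N$.

\section{Signal Reconstruction}\label{sec:recon}

\subsection{Main algorithm for Fourier interpolation}

\begin{proof}[Proof of Theorem~\ref{thm:main}, except part 3]
Use the filters of index at most $i_0=\lceil\log(Ck^2/\delta^2)\rceil$. By Theorem~\ref{thm:sup},
\begin{equation}\label{eq:edge}
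\|x^*-G_{i_0}x^*\|\le\delta\|x^*\|.
\end{equation}
Next choose $L=\lceil C\log(k/\delta)\rceil$ so large that every factor of the form $\poly(k,L,2^{i_0})2^{-L}$ in this section is at most $\delta$.

Consider a filter $H$ with interval $I=[t_I,t_I+\ell]$. Lemma~\ref{lem:sparse} gives $p_I$ with $|Hx^*-p_I|\le\delta\|x^*\|$ on $I$. As a function of $u$, the signal $p_I(t_I+\ell u)$ has at most $K=O(kL^3)$ frequencies. They are integers of absolute value at most $N=O(F+k^2+K)$.

Apply Theorem~\ref{thm:periodic} to $\varphi(u)=(Hx)(t_I+\ell u)$, $u\in[0,1)$, with
\[
b=0,\qquad J=\lceil10/\alpha\rceil,\qquad s=\lceil J\log(1/\delta)/\log k\rceil .
\]
The noise in this application is $Hg+(Hx^*-p_I)$. Returning to the variable $t$, we obtain a $K$-sparse signal $y_I$, with frequencies in $\Z/\ell$, such that
\begin{equation}\label{eq:piece}
\|y_I-p_I\|^2_{L^2(I)}\lesssim\delta^2\|p_I\|^2_{L^2(I)}+\ell\E_{u\sim\mu}|g(t_I+\ell u)|^2+\ell\delta^2\|x^*\|^2 .
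\end{equation}

Let $(S,w)$ be the distribution of $t_I+|I|u$, where $I$ is chosen with probability proportional to its length and $u\sim\mu$. Put $\N=\|g\|_{S,w}+\delta\|x^*\|$. The lengths of the intervals sum to $\Theta(1)$, so summing \eqref{eq:piece} gives
\begin{equation}\label{eq:sum}
\sum_I\|y_I-p_I\|^2_{L^2(I)}\lesssim\N^2 .
\end{equation}
Output $y=\sum_I\mathbf 1_Iy_I$, which has $O(kL^4)$ terms. The intervals have bounded overlap, and the filters sum to $G_{i_0}$. So \eqref{eq:edge} and \eqref{eq:sum} give $\|y-x^*\|\lesssim\N$.

There are $O(L)$ intervals, $s=O(L)$, and $5/J\le\alpha/2$. Since $\log N=O(\max\{\log k,\log F,\log L\})$, we also have
\[
(\log N)^{O(\log\log N)}\lesssim k^{\alpha/4}\,L\,(\log F)^{O(\log\log F)} .
\]
The sample and time bounds now follow from Theorem~\ref{thm:periodic}. If $\delta\ge k^{-\alpha/11}$, then $s=1$, which gives the faster bound in part 1. For part 2, divide the failure probability equally among the intervals.
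\end{proof}

\begin{corollary}\label{cor:oblivious}
Let $x^*$ and $g\in L^2[0,T]$ be fixed in advance. With $O(m\log(1/\rho))$ non-adaptive samples and $O(m\log^2(1/\rho))$ time, one obtains $\|y-x^*\|_T\lesssim\|g\|_T+\delta\|x^*\|_T$ with probability at least $1-\rho$.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:periodic} holds for every translate of $\mu$, because translation only rotates the coefficients. For a uniformly random translate, $\E\|g\|_{S,w}^2\lesssim\|g\|^2$. So one run of the randomized decoder satisfies \eqref{eq:sum}, with $\N=\|g\|+\delta\|x^*\|$, with probability at least $0.9$.

Repeat $O(\log(1/\rho))$ times and use the min-of-medians rule of \cite{sswz}. That is, keep the tuple $(y_I)$ whose median distance to the other tuples, in the norm of \eqref{eq:sum}, is smallest. If two thirds of the runs succeed, this tuple is within $O(\N)$ of a successful one.
\end{proof}

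\subsection{Fourier-sparse output}
We now prove part 3 of Theorem~\ref{thm:main}. The only property of the $y_I$ that we use, besides their form, is \eqref{eq:sum}. So the conversion also applies to Corollary~\ref{cor:oblivious}.

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 3]
We construct a space of dimension $k^2\poly(L)$ at distance $O(\N)$ from $x^*$, and project $y$ onto it. By Theorem~\ref{thm:sup}, we can fix $\ell_1=2^{-i_1}=\Theta(k^{-2})$, with $i_1\le i_0$, such that every $k$-sparse $z$ satisfies
\begin{equation}\label{eq:interior}
\|z\|\le2\|z\|_{L^2[3\ell_1,1-3\ell_1]} .
\end{equation}
Put $G=G_{i_1}$ and $R=Ck^2L^2$, with $C$ large.

\paragraph{The interior.}
For filters of index at most $i_1$, the frequencies of $p_I$ lie in $[-F-R,F+R]$. Delete all other frequencies from $y_I$, which can only reduce its distance to $p_I$. Let $h$ be the sum of the resulting functions $\bar Hy_I$ over these filters. Since $\bar HH=H$, we have $\|h-Gx^*\|\lesssim\N$.

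\paragraph{The endpoints.}
For $\xi\in R\Z$ put
\[
\phi_\xi(f)=\chi\big(2+(f-\xi)/R\big)-\chi\big(1+(f-\xi)/R\big).
\]
These functions sum to $1$, and $\phi_\xi$ is supported within distance $R$ of $\xi$. Let $\Xi$ be the set of $\xi\in R\Z$ within $2R$ of a frequency used in $h$. Then $|\Xi|=O(kL^4)$, and $\Phi=\sum_{\xi\in\Xi}\phi_\xi$ equals $1$ within $R$ of each such frequency. Define
\[
x_\xi(t)=\sum_jv_j\phi_\xi(f_j)e(f_jt)=\int_\R\psi_\xi(u)x^*(t-u)\,du,\qquad\text{where }\wh{\psi_\xi}=\phi_\xi .
\]
We have $|\psi_\xi(u)|\lesssim R\exp(-c\sqrt{R|u|})$. This decay dominates the growth allowed by Theorem~\ref{thm:growth}. Consequently $\|x_\xi\|\lesssim k\|x^*\|$. For $t\in[0,1]$, the range $|u|>\ell_1$ contributes only $O(k2^{-L}\|x^*\|)$ to the integral.

The signal $z=x^*-\sum_{\xi\in\Xi}x_\xi$ is $k$-sparse. On $[3\ell_1,1-3\ell_1]$, the last estimate shows that $z$ is within $\delta\|x^*\|$ of the inverse Fourier transform of $(1-\Phi)\wh{Gx^*}$. By Plancherel's theorem, this transform has norm at most
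\[
\|Gx^*-h\|+\|(1-\Phi)\wh h\|_{L^2(\R)}\lesssim\N+\delta(\|x^*\|+\N)\lesssim\N .
\]
Here we applied \eqref{eq:gevrey} to each term of $h$, at distance at least $R$ from its frequency. Now \eqref{eq:interior} gives $\|z\|\lesssim\N$. Hence $x^*$ is within $O(\N)$ of
\begin{equation}\label{eq:model}
h+(1-G)\sum_{\xi\in\Xi}x_\xi .
\end{equation}

\paragraph{Polynomial approximation.}
On $[0,1]$, the signal \eqref{eq:model} is a sum of $O(kL^4)$ terms $e(\xi t)u(t)$. The frequencies $\xi$ are known, and the nonzero terms have $|\xi|\le F+R$. For each term there is an $\ell\gtrsim\ell_1$ such that $t(1-t)=O(\ell)$ on the support of $u$, and
\[
\|u^{(L)}\|\le\poly(k)\,(CL^2/\ell)^L\,(\|x^*\|+\N).
\]
For the terms of $h$ this is \eqref{eq:gevrey}. For the others, combine \eqref{eq:gevrey}, which also holds for $G$ in its derivative form with $\ell=\ell_1$, with Lemma~\ref{lem:diff} and the Leibniz rule.

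Let $u_i$ be the coefficients of $u$ in the orthonormal Legendre basis of $L^2[0,1]$. The orthogonality of the derivatives of Legendre polynomials gives
\[
\sum_{i\ge L}\frac{(i+L)!}{(i-L)!}|u_i|^2=\int_0^1\big(t(1-t)\big)^L|u^{(L)}(t)|^2dt .
\]
So truncation at degree $D\ge2L$ has error at most
\[
\poly(k)\,\Big(\frac{CL^2}{D\sqrt\ell}\Big)^L(\|x^*\|+\N).
\]
For $D=C'kL^2$, these errors total $O(\N)$.

If $|\xi|>F$, replace $\xi$ by the nearer of $\pm F$, and expand $e((\xi\mp F)t)$ to Taylor degree $O(R)$. We conclude that $x^*$ is within $O(\N)$ of a known space $V$ spanned by functions $t^ie(\xi t)$ with $|\xi|\le F$. Its dimension is $O(kL^4D+R)=O(k^2L^6)$.

\paragraph{Projection.}
The orthogonal projection of $y$ onto $V$ is within $\|y-x^*\|+\dist(x^*,V)\lesssim\N$ of $x^*$. All inner products have closed forms, and solving the normal equations takes $k^{2\omega}\poly(L)$ time.

Finally, as in \cite[Lemma 8.8]{ckps}, replace $t$ in each polynomial by $(e(\gamma t)-1)/(2\pi\ii\gamma)$. Choose the sign of $\gamma$ to point from $\xi$ into $[-F,F]$. Choose $|\gamma|$ small enough, given the computed coefficients, that all frequencies stay in $[-F,F]$ and the signal changes by at most $\delta\|y\|$. The result has $O(k^2L^6)$ frequencies and satisfies \eqref{eq:main}.
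\end{proof}

\section{Structure of Our Fourier Interpolation Algorithm}\label{sec:structure}
\begin{enumerate}
\item Build the moduli (Lemmas~\ref{lem:spread} and \ref{lem:isolate}) and the offsets. Copy the resulting sample set into the interval of each filter.
\item On each interval, repeat the following $s$ times (Theorem~\ref{thm:periodic}).
\begin{enumerate}
\item Run \textsc{HashToBins} on the filtered residual (Lemma~\ref{lem:bin}).
\item Take medians within each level (Lemma~\ref{lem:level}).
\item Merge the levels by \eqref{eq:merge}, update the estimate, and keep its $K$ largest entries.
\end{enumerate}
\item Add the pieces. If a Fourier-sparse output is required, project onto $V$ and convert the polynomials to tones.
\end{enumerate}

\end{document}
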